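\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Hs}{\mathcal H}
\newcommand{\Sz}{\mathcal S}
\newcommand{\Q}{\mathcal Q}
\newcommand{\one}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[No Cauchy integral beyond $L^2$]{Smooth pseudoconvex domains with no Cauchy integral beyond $L^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a smoothly bounded pseudoconvex domain in $\C^n$, $n\ge2$, on which no Cauchy integral satisfies an $L^p$--$L^q$ estimate beyond those implied by the $L^2$ estimate. On this domain the Cauchy--Szeg\H o projection of a function lying in $L^p$ for all $p<2$ can fail to have boundary values on a set of positive measure. The same method gives strongly pseudoconvex domains, barely less regular than $C^{1,1}$, whose Hardy spaces are uncomplemented in $L^p$ for all $p\ne2$.
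\end{abstract}
\maketitle

\section{Introduction}

This paper determines how much of the $L^p$-theory of Cauchy integrals survives on a general smoothly bounded pseudoconvex domain in $\C^n$, $n\ge2$. Lanzani and Stein \cite{LS3} proved that a strongly pseudoconvex domain of class $C^2$ carries Cauchy integrals that are bounded on $L^p$ for $1<p<\infty$, and they deduced the same bounds for the Cauchy--Szeg\H o projection. We show that without strong pseudoconvexity only the $L^2$ estimate remains, however the Cauchy integral is chosen.

\subsection{Background}
Two questions should be kept apart. One is whether the orthogonal projection onto the Hardy space is bounded on $L^p$. The other is whether any projection onto it is.

\smallskip
$\bullet$ For $n=1$ the answers differ. On a Lipschitz domain the Cauchy--Szeg\H o projection may be bounded only for a limited range of $p$ \cite{LS1}. The Cauchy integral is nevertheless bounded for all $1<p<\infty$ \cite{Ca,CMM}, and the Cauchy integral of an integrable function has boundary values almost everywhere.

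\smallskip
$\bullet$ For $n\ge2$ there is no canonical Cauchy integral, and the situation is as follows.

\emph{(a)} The $L^p$-theory holds on smooth strongly pseudoconvex domains \cite{PS,KS}, on domains of finite type in $\C^2$ \cite{NRSW}, and on convex domains of finite type \cite{MS}. The results with minimal smoothness are in \cite{LS2,LS3}.

\emph{(b)} The counterexamples we know of concern particular operators. For the Cauchy--Leray integral see \cite{BL,LS4}. Munasinghe and Zeytuncu \cite{MZ} found piecewise smooth pseudoconvex domains whose Cauchy--Szeg\H o projection is bounded only for $p=2$. For smooth worm domains, unboundedness for a given $p\ne2$ and a suitable winding is announced in \cite{LS5}; see also \cite{MP}. Such results leave open the possibility that a better operator exists, as it does in the plane.

\emph{(c)} Estimates for $\bar\partial$ can fail for $p>2$ on smooth pseudoconvex domains \cite{FS,Be}, and for $p=\infty$ even in finite type \cite{Du}. The range $p<2$ has looked more favorable, because H\"ormander's method reaches it through plurisubharmonic weights. For instance, Xing \cite{X} has recently proved the $H^p$ corona theorem for $p\le2$ on every bounded pseudoconvex domain of class $C^2$.

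\subsection{Main results}
Let $\sigma$ be surface measure on $bD$. As in \cite{LS3}, the Hardy space $\Hs^p(bD)$ is the closure in $L^p(bD)=L^p(bD,\sigma)$ of the functions holomorphic in $D$ and continuous on $\overline D$. We use the weakest reasonable notion of Cauchy integral. A \emph{Cauchy transform} of $D$ is any linear map
\[
T:C(bD)\to\Hs^1(bD)\quad\text{with}\quad TF=F\ \text{ for all entire functions }F.
\]
It is \emph{of type $(p,q)$} if $\|Tf\|_q\le C\|f\|_p$. No kernel or symmetry is assumed. Examples are the Cauchy--Szeg\H o projection $\Sz$, its versions for all positive continuous weights, and any bounded projection of $L^p$ onto $\Hs^p$.

\begin{Thm}[Main Theorem]\label{T:main}
For each $n\ge2$ there is a bounded domain $D\subset\C^n$, with a $C^\infty$ plurisubharmonic defining function, on which every Cauchy transform $T$ has both of the following properties.
\begin{itemize}
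\item[(a)] There are $f_\nu\in C(bD)$, bounded in $L^2$ and tending to $0$ in measure, with $\|Tf_\nu\|_1\ge1$.
\item[(b)] The functions $|Tf|^2$, where $f\in C(bD)$ and $|f|\le1$, are not uniformly integrable.
\end{itemize}
Consequently, for $1\le p,q\le\infty$, the domain $D$ has a Cauchy transform of type $(p,q)$ if and only if $q\le2\le p$.
\end{Thm}

So no Cauchy integral maps $L^p$ boundedly into $\Hs^1$ for any $p<2$, and none maps continuous functions boundedly into $L^q$ for any $q>2$. Properties (a) and (b) also exclude a logarithmic gain over $L^2$ on either side. By contrast, a plurisubharmonic defining function makes $\Sz$ bounded on all $L^2$-Sobolev spaces \cite{BS}.

For $\Sz$ even the existence of boundary values fails. We write $\mathbf Sf$ for the holomorphic function obtained by integrating $f$ against the Cauchy--Szeg\H o kernel.

\begin{Thm}\label{T:div}
On the domain of Theorem \ref{T:main} the weakly pseudoconvex points form a set of positive measure. There is $f\in\bigcap_{p<2}L^p(bD)$ such that $\mathbf Sf$ is unbounded on a transversal segment ending at almost every one of these points.
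\end{Thm}

In particular $\mathbf Sf$ is not in the Nevanlinna class, whose members have nontangential limits almost everywhere \cite{St}.

The next theorem shows how little either hypothesis of \cite{LS3} can be relaxed. We write points of $\C^n$ as $(z,w)$, with $z\in\C$ and $w\in\C^{n-1}$.

\begin{Thm}\label{T:local}
Let $n\ge2$, and let $\omega$ be a modulus of continuity with $\omega(t)/t\to\infty$ as $t\to0$. There are bounded pseudoconvex domains $D\subset\C^n$ of each of the following kinds.
\begin{itemize}
\item[(i)] $D$ is of class $C^\infty$, and is strongly pseudoconvex except on the sphere $bD\cap\{z=0\}$, which is a circle when $n=2$.
\item[(ii)] $D$ has a uniformly strictly plurisubharmonic defining function of class $C^{1,\omega}$. This function is $C^\infty$ off $\{z=0\}$, and is arbitrarily close in $C^{1,\omega}$ to that of the unit ball.
\end{itemize}
These domains have no Cauchy transform of type $(p,p)$ for any $p\ne2$. For $1\le p<2$, the space $\Hs^p(bD)$ is not even isomorphic to a complemented subspace of a space $L^p(\mu)$.
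\end{Thm}

Thus for $1<p<2$ these Hardy spaces are not isomorphic to that of the ball.

Finally, in $\C^2$ we can say exactly how much smoothness makes up for the lack of strong pseudoconvexity. Let $1=m_0\le m_1\le\cdots$ be logarithmically convex, with $\sup_k(m_{k+1}/m_k)^{1/k}<\infty$. Let $\mathcal E$ be the Denjoy--Carleman class defined by the local bounds $|\partial^\alpha f|\le C^{|\alpha|+1}|\alpha|!\,m_{|\alpha|}$.

\begin{Thm}\label{T:qa}
If $\mathcal E$ is quasi-analytic, then $\Sz$ is bounded on $L^p$, $1<p<\infty$, for every bounded pseudoconvex domain in $\C^2$ with a defining function in $\mathcal E$. If $\mathcal E$ is not quasi-analytic, the domain of Theorem \ref{T:main} can be given a defining function in $\mathcal E$.
\end{Thm}

The first half is a short deduction from \cite{NRSW}. We make no claim about strongly pseudoconvex domains of class exactly $C^{1,1}$, or about finite type when $n\ge3$.

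\smallskip
The proof of Theorem \ref{T:main} has four steps.

\smallskip
\emph{Step 1: Lacunary frequencies.} We use Hartogs domains $|w|<e^{-\varphi(z)}$ and a lacunary sequence of degrees $k_j$ in $w$. Paley's inequality and a Riesz product turn any estimate for $T$ into a square function estimate in the variable $z$.

\emph{Step 2: Poles.} We let $\Delta\varphi$ put mass $2\pi/k_j$ near each point of a grid of mesh $\delta_j$. In degree $k_j$, holomorphic functions then look like meromorphic functions of $z$ with simple poles on this grid. The finer grids are too light to be felt in this degree, and the coarser ones are absorbed by a polynomial factor.

\emph{Step 3: Residues.} A nonzero residue forces a profile of size $1/|z-a|$. The square of this profile has equal mass at every scale. As a result, $m$ grids with residues of size one force a square function of typical size $(m\log m)^{1/2}$, rather than $m^{1/2}$.

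\emph{Step 4: Two alternatives.} We cut a function that $T$ reproduces into a part near the poles and a part away from them. One of the two parts must generate the residues. Whichever it is, Step 3 gives an output much larger than the input.

\smallskip
Hartogs domains built from many small masses were used for $\bar\partial$ by Forn\ae ss--Sibony \cite{FS} and Berndtsson \cite{Be}. The arithmetic between masses and frequencies is central in Christ--Fu \cite{CF}. Step 3 is modeled on sums of independent random variables, as in Rosenthal \cite{Ro1}.

\subsection{Organization of the paper}
Part I (Sections \ref{S:hartogs}--\ref{S:res}) constructs the domains and carries out Steps 1--3. In Part II, Section \ref{S:alt} proves Theorem \ref{T:main}, Section \ref{S:div} proves Theorem \ref{T:div}, and Section \ref{S:min} proves Theorems \ref{T:local} and \ref{T:qa}.

\section*{Part I: The domains}

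\section{Hartogs domains and lacunary coefficients}\label{S:hartogs}

\subsection{The class of domains}
Let $\chi$ be a smooth convex function on $\C$ with minimum $0$, such that $\Omega=\{\chi<1\}$ is relatively compact in $\Delta_4=\{|z|<4\}$. Let $\psi$ be subharmonic and $C^1$ on $\Delta_4$. Put
\[
\rho=e^{2\psi(z)}|w|^2+\chi(z)-1,\qquad D=\{\rho<0\}.
\]
Then $\rho$ is plurisubharmonic. Also $d\rho\ne0$ on $bD$: this is clear where $w\ne0$, and where $w=0$ it follows from the convexity of $\chi$. We have
\[
D=\{z\in\Omega,\ |w|<e^{-\varphi(z)}\},\qquad \varphi=\varphi_0+\psi,\quad \varphi_0=-\tfrac12\log(1-\chi),
\]
and $\varphi_0$ is convex. When $\psi$ is smooth, the weakly pseudoconvex points are exactly those with $w\ne0$ and $\Delta\varphi(z)=0$.

Let $\Sp$ be the unit sphere of $\C^{n-1}$, with normalized measure $d\zeta$. We identify $bD\setminus\{w=0\}$ with $\Omega\times\Sp$ by $w=e^{-\varphi(z)}\zeta$. The density of $\sigma$ with respect to $dA(z)\,d\zeta$ is a constant times
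\[
e^{-(2n-4)\varphi}\big(e^{-2\varphi}+\tfrac14|\nabla e^{-2\varphi}|^2\big)^{1/2}.
\]
It is bounded on $\Omega$, and bounded below on compact subsets of $\Omega$. Integrals over sets $E\times\Sp$ will be taken with respect to $dA\,d\zeta$, and $|E|$ denotes area.

\subsection{Coefficients}
Fix positive integers $k_j$ with $k_{j+1}\ge3k_j$. By the theorem of Ryll and Wojtaszczyk \cite{RW}, there are holomorphic polynomials $W_j(w)$, homogeneous of degree $k_j$, with $|W_j|\le1$ on $\Sp$ and $\|W_j\|_{L^2(\Sp)}\ge c_n>0$. For $n=2$ take $W_j=w^{k_j}$. For $f\in L^1(bD)$ define
\[
f^{[j]}(z)=\|W_j\|_{L^2(\Sp)}^{-2}\int_\Sp f(z,\zeta)\overline{W_j(\zeta)}\,d\zeta .
\]

\begin{Lem}\label{L:coef}
If $f\in\Hs^1(bD)$, then $e^{k_j\varphi}f^{[j]}$ is holomorphic in $\Omega$, and for almost every $z$
\begin{equation}\label{E:paley}
\Big(\sum_j|f^{[j]}(z)|^2\Big)^{1/2}\lesssim\int_\Sp|f(z,\zeta)|\,d\zeta .
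\end{equation}
\end{Lem}

\begin{proof}
If $f$ is holomorphic in $D$ and continuous on $\overline D$, the first claim follows from its homogeneous expansion in $w$. It is preserved under $L^1$ limits.

Let $f_k(z,\zeta)$ be the $k$-th Fourier coefficient of $\alpha\mapsto f(z,e^{i\alpha}\zeta)$. These coefficients vanish for $k<0$, so Paley's inequality \cite{Zy} gives
\[
\Big(\sum_j|f_{k_j}(z,\zeta)|^2\Big)^{1/2}\lesssim\int_0^{2\pi}|f(z,e^{i\alpha}\zeta)|\,d\alpha .
\]
Since $|f^{[j]}(z)|\lesssim\int_\Sp|f_{k_j}|\,d\zeta$, Minkowski's inequality yields \eqref{E:paley}.
\end{proof}

These are the only properties of $\Hs^1$ that we use in Theorems \ref{T:main} and \ref{T:local}.

\subsection{Passage to square functions}
Let $C_0(\Omega)$ be the space of continuous functions on $\overline\Omega$ that vanish on $b\Omega$. If $g\in C_0(\Omega)$, then $gW_j=g(z)W_j(\zeta)$ is continuous on $bD$. For a Cauchy transform $T$ we write
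\[
T_jg=T(gW_j)\in\Hs^1(bD).
\]

\begin{Lem}\label{L:transfer}
Let $g_j\in C_0(\Omega)$ for $j$ in a finite set $J$. Let $E\Subset\Omega$ be measurable and $q\in\{1,2\}$. Then there is $f\in C(bD)$ with $|f|\le4(\sum_J|g_j|^2)^{1/2}$ and
\[
\Big\|\Big(\sum_J|(T_jg_j)^{[j]}|^2\Big)^{1/2}\Big\|_{L^q(E)}\lesssim\|Tf\|_{L^q(E\times\Sp)} .
\]
\end{Lem}

\begin{proof}
Let $G=(\sum_J|g_j|^2)^{1/2}$. We use the classical Riesz product (see \cite{Zy})
\[
h=2G\,\Im\prod_{j\in J}\big(1+i\Re(g_jW_j/G)\big),
\]
with $h=0$ where $G=0$. The product has modulus at most $e^{1/2}$, so $|h|\le4G$ and $h$ is continuous.

The function $h^\alpha(z,\zeta)=h(z,e^{i\alpha}\zeta)$ is a trigonometric polynomial in $\alpha$. Because $k_{j+1}\ge3k_j$, its coefficient of order $k_j$ is $g_jW_j$. By the linearity of $T$,
\[
(T_jg_j)^{[j]}=\frac1{2\pi}\int_0^{2\pi}e^{-ik_j\alpha}(Th^\alpha)^{[j]}\,d\alpha .
\]
Minkowski's inequality and \eqref{E:paley} now bound the left side of the asserted inequality by a constant times the mean of $\|Th^\alpha\|_{L^q(E\times\Sp)}$. Take $f=h^\alpha$ for a suitable $\alpha$.
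\end{proof}

\section{Construction of the potentials}\label{S:constr}

\subsection{Blocks, squares and discs}
For $\nu\ge1$ put
\[
N_\nu=4^{\nu+1},\qquad r_\nu=2^{-N_\nu},\qquad M_\nu=2^{-\nu-9}r_\nu^{-2}.
\]
We divide the indices $j=1,2,\dots$, which we call \emph{generations}, into consecutive blocks $B_\nu$ of length $M_\nu$. For $j\in B_\nu$ we write $r(j)=r_\nu$. Then $\sum_jr(j)^2=2^{-9}$.

Each block is assigned a dyadic square $S_\nu$, and each generation a mesh $\delta_j$, in one of two ways.
\begin{itemize}
\item \emph{Nested arrangement.} $S_\nu=[0,1]^2$ for all $\nu$, $\delta_1=1$, and $\delta_{j+1}=r(j)\delta_j$ for all $j$.
\item \emph{Separated arrangement.} $S_\nu=[2^{-\nu-1},2^{-\nu-1}+s_\nu]\times[0,s_\nu]$, where $s_\nu\le2^{-\nu-2}$ is a power of $2$. The first generation of $B_\nu$ has mesh $s_\nu$, and $\delta_{j+1}=r_\nu\delta_j$ within the block.
\end{itemize}

For $j\in B_\nu$ we define inductively $\Q_j$ as the family of dyadic squares of side $\delta_j$ in $S_\nu$ that meet no disc of an earlier generation. Each $Q\in\Q_j$, with center $a_Q$, carries three \emph{poles}, namely $a_Q$ and $a_Q\pm\delta_j/4$. Let $A_j$ be the set of all these poles. The \emph{discs of generation $j$} are the closed discs of radius $r(j)\delta_j$ centered at the points of $A_j$. Let $K_j$ be the union of the squares in $\Q_j$.

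A square excluded because of a disc of generation $i$ lies in the concentric disc of three times the radius. So generation $i$ excludes at most the fraction $27\pi r(i)^2$ of $S_\nu$, and
\begin{equation}\label{E:Kj}
|K_j|\ge\tfrac34|S_\nu|,\qquad j\in B_\nu .
\end{equation}

\subsection{Potentials and frequencies}
Fix a smooth radial function $\eta$ of integral one, which is positive in the open unit disc and zero elsewhere. Let $\ell_j$ be the convolution of $\log|z|$ with the dilate of $\eta$ of integral one and radius $r(j)\delta_j$. Then $\ell_j$ is smooth and subharmonic, and
\begin{equation}\label{E:ell}
\begin{gathered}
\ell_j\ge\log|z|,\qquad \ell_j\ge\log(r(j)\delta_j)-C,\\
\ell_j=\log|z|\quad\text{for }|z|\ge r(j)\delta_j .
\end{gathered}
\end{equation}
We set
\[
\psi_j(z)=\frac1{k_j}\sum_{a\in A_j}\ell_j(z-a),\qquad\psi=\sum_j\psi_j .
\]
The $k_j$ will be powers of $2$ with $k_{j+1}\ge4k_j$. They will be chosen so that, for each $j\in B_\nu$, there is an affine holomorphic function $\Lambda_j$ for which
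\begin{equation}\label{E:theta}
\Theta_j:=k_j\Big(\varphi_0+\sum_{i>j}\psi_i-\Re\Lambda_j\Big)\quad\text{satisfies}\quad
\begin{cases}\Theta_j\ge-C&\text{on }\Omega,\\ \Theta_j\le C&\text{on }S_\nu.\end{cases}
\end{equation}
Here $C$ is an absolute constant. We achieve this in three ways.

\smallskip
\emph{The domain of Theorems \ref{T:main} and \ref{T:div}.} Use the nested arrangement. Let $\chi(x+iy)=\chi_0(x)+\chi_0(y)$. Here $\chi_0$ is smooth, vanishes on $[0,1]$, has $\chi_0''>0$ elsewhere, and is at least $1$ outside $[-1,2]$. With $k_0=1$, choose the $k_j$ successively so large that
\begin{equation}\label{E:kchoice}
k_{j-1}\|\psi_j\|_{C^j(\Delta_4)}\le2^{-j}.
\end{equation}
Then $\psi$ is $C^\infty$, and $k_j\sum_{i>j}|\psi_i|\le1$. Since $\varphi_0\ge0$, with equality on $[0,1]^2$, condition \eqref{E:theta} holds with $\Lambda_j=0$.

\smallskip
\emph{The domain of Theorem \ref{T:local}(i).} Use the separated arrangement with $s_\nu=2^{-\nu-2}$, and choose the $k_j$ by \eqref{E:kchoice}. Then take $\chi=\chi_1(|z|^2)$, where $\chi_1$ is smooth and convex, $\chi_1(0)=0$, $\chi_1(1)\ge1$, and $\chi_1'>0$ on $(0,\infty)$. We also require $\chi_1$ to be so small on $[0,1/4]$, and so flat at $0$, that $k_j\varphi_0\le1$ on $S_\nu$ for all $j\in B_\nu$. This is possible because the squares $S_\nu$ tend to $0$.

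Again \eqref{E:theta} holds with $\Lambda_j=0$. Moreover $\Delta\varphi>0$ for $z\ne0$.

\smallskip
\emph{The domain of Theorem \ref{T:local}(ii).} Use the separated arrangement and $\chi=|z|^2$. Suppose the blocks before $B_\nu$ have been fixed. Let $s=s_\nu$, let $z_\nu$ be the center of $S_\nu$, and put $\xi=(z-z_\nu)/s$. For $i\in B_\nu$ we have
\[
\psi_i=k_i^{-1}\big(\#A_i\cdot\log s+\Xi_i(\xi)\big),
\]
where $\#A_i$ and $\Xi_i$ do not depend on $s$. For some $C_\nu$ independent of $s$, we have $\Xi_i\ge-C_\nu$ everywhere and $\Xi_i\le C_\nu$ over $S_\nu$. Also $\Xi_i$ has logarithmic growth and bounded first and second derivatives.

Let $q_\nu\ge\max(4,M_\nu C_\nu)$ be a power of $2$, and let $j_\nu$ be the last generation of $B_\nu$. Put $k_j=s^{-2}q_\nu^{\,j-j_\nu}$ for $j\in B_\nu$. The sum $\Psi_\nu=\sum_{i\in B_\nu}\psi_i$ then satisfies, on $\Delta_4$,
\[
|\Psi_\nu|\le C'_\nu s^2\log(1/s),\qquad|\nabla\Psi_\nu(z)-\nabla\Psi_\nu(z')|\le C'_\nu\min(|z-z'|,s),
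\]
and $|\nabla\Psi_\nu|\le C_\nu's$, with $C_\nu'$ independent of $s$.

Given $\epsilon>0$, the hypothesis on $\omega$ lets us take $s$ so small that $\|\Psi_\nu\|_{C^{1,\omega}}\le\epsilon2^{-\nu}$. We also take $s$ so small that the new $k_j$ are at least $4k_{j_{\nu-1}}$, and that $k_{j_{\nu-1}}|\Psi_\nu|\le2^{-\nu}$. (For $\nu=1$ read $k_{j_0}=1$.)

For $j\in B_\nu$, let $\Re\Lambda_j$ be the tangent plane of $\varphi_0$ at $z_\nu$, plus the constant $\sum_{j<i\le j_\nu}k_i^{-1}\#A_i\cdot\log s$. The convex function $\varphi_0$ lies above its tangent plane, and is within $Cs^2\le C/k_j$ of it on $S_\nu$. The terms $k_jk_i^{-1}\Xi_i$ have a sum that is at least $-1$ everywhere and at most $1$ on $S_\nu$. The later blocks contribute at most $1$ in absolute value. So \eqref{E:theta} holds.

We have $\|\psi\|_{C^{1,\omega}}\le\epsilon$. Near any $z\ne0$ all but finitely many $\Psi_\nu$ are harmonic, so $\psi$ is $C^\infty$ off $0$. The complex Hessian of $\rho$ is at least $e^{2\psi}|dw+2w\psi_z\,dz|^2+|dz|^2$, which is uniformly positive.

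\section{Test functions and residues}\label{S:res}

From now on $D$ is any of the three domains. We call a pair $(\nu,S)$ \emph{admissible} if $S\subset S_\nu$ is a dyadic square, and for all $j\in B_\nu$ its side $s$ is at least $\delta_j$ and $|K_j\cap S|\ge|S|/2$. By \eqref{E:Kj}, the pair $(\nu,S_\nu)$ is always admissible.

Fix an admissible pair. We write $B,N,r,M$ for $B_\nu,N_\nu,r_\nu,M_\nu$, and consider only generations $j\in B$ and squares $Q\subset S$. Implicit constants never depend on $\nu$, $S$ or $j$.

\subsection{The profile of a pole}
Put $d_j(z)=\dist(z,A_j)/\delta_j$. Let $e_j(z)$ be the supremum of $1/\max(d_j,r)$ over the dyadic square of side $r\delta_j$ that contains $z$. Then
\[
\frac1{\max(d_j,r)}\le e_j\le\frac3{\max(d_j,r)},\qquad e_j\le\frac1r .
\]
Hence, for $H>0$,
\begin{equation}\label{E:weak}
|\{z\in S:e_j>H\}|\lesssim H^{-2}|S| .
\end{equation}
Write $e_j\wedge H=\min(e_j,H)$. Integrating \eqref{E:weak} gives, for $2\le H\le1/r$,
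\begin{equation}\label{E:logs}
\int_S(e_j\wedge H)^2\lesssim|S|\log H,\qquad\int_{S\cap\{e_j\ge H\}}e_j^2\lesssim|S|\Big(1+\log\frac1{rH}\Big).
\end{equation}

\subsection{Test functions}
The ratios $k_j/k_i$, $i\le j$, are integers. So we may define
\[
P_j(z)=\prod_{i\le j}\prod_{a\in A_i}(z-a)^{k_j/k_i},\qquad u_j=e^{k_j\Lambda_j}P_j\,e^{-k_j\varphi}.
\]
Then
\[
\log|u_j|=-\Theta_j+\sum_{i\le j}\frac{k_j}{k_i}\sum_{a\in A_i}\big(\log|z-a|-\ell_i(z-a)\big).
\]
By \eqref{E:ell}, each term of the double sum is nonpositive and vanishes outside its disc. Together with \eqref{E:theta} this gives
\begin{equation}\label{E:u}
|u_j|\lesssim\min(1,d_j/r)\ \text{ on }\Omega,\qquad|u_j|\gtrsim1\ \text{ on }K_j\cap\{d_j\ge r\}.
\end{equation}

The rational function $\vartheta(\xi)=1/(\xi-16\xi^3)$ has simple poles at $0$ and $\pm1/4$. It has residue $1$ at $0$, and is $O(|\xi|^{-3})$ at infinity. If $V\subset S$ is a union of squares of $\Q_j$, we set
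\[
F_j^V=u_j\sum_{Q\subset V}\vartheta\Big(\frac{z-a_Q}{\delta_j}\Big).
\]
Finally, let $\tau(z)=(1+|z-z_S|/s)^{-3}$, where $z_S$ is the center of $S$. Then $\tau\approx1$ on $S$, and $\|\tau\|_{L^p(\C)}\lesssim|S|^{1/p}$ for $p\ge1$.

\begin{Lem}\label{L:test}
We have $F_j^V\in C_0(\Omega)$, and $F_j^VW_j$ is the restriction to $bD$ of an entire function. Moreover
\[
|F_j^V|\lesssim\tau+\one_V\,e_j .
\]
\end{Lem}

\begin{proof}
The zeros of $P_j$ cancel the poles of the sum, and $e^{-k_j\varphi}W_j(\zeta)=W_j(w)$ on $bD$. This proves the first two claims.

The squares that do not contain $z$ contribute $O(1)$ to the sum, because $|\xi|^{-3}$ is summable over a planar lattice. If $|z-z_S|\ge2s$, they contribute $O\big((s/\delta_j)^2(\delta_j/|z-z_S|)^3\big)=O(\tau)$. A square $Q\subset V$ that contains $z$ contributes $O(1/d_j)$. Now apply \eqref{E:u}.
\end{proof}

\subsection{Residues}
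Let $f\in\Hs^1(bD)$. By Lemma \ref{L:coef}, the function $f^{[j]}/u_j$ is meromorphic. In the disc $|z-a_Q|\le\delta_j/8$ it has at most one pole, which is simple and lies at $a_Q$. We define a function $\beta_j(f)$ on $K_j\cap S$, linear in $f$, by
\[
\beta_j(f)=\delta_j^{-1}\operatorname{Res}_{a_Q}\big(f^{[j]}/u_j\big)\quad\text{on }Q\in\Q_j .
\]
Since $(F_j^VW_j)^{[j]}=F_j^V$, we have
\begin{equation}\label{E:resone}
\beta_j(F_j^VW_j)=\one_V .
\end{equation}

\begin{Lem}\label{L:res}
Let $r\le t_1<t_2\le1/8$ and $Q\in\Q_j$. Let $\Gamma$ be the annulus $t_1\delta_j<|z-a_Q|<t_2\delta_j$, and let $\beta$ be the value of $\beta_j(f)$ on $Q$. Then
\[
\int_\Gamma|f^{[j]}|\,e_j\gtrsim|\beta|\,|Q|\log\frac{t_2}{t_1},\qquad
\int_\Gamma|f^{[j]}|^2\gtrsim|\beta|^2|Q|\log\frac{t_2}{t_1}.
\]
\end{Lem}

\begin{proof}
On the circle $|z-a_Q|=t\delta_j$, with $r\le t\le1/8$, we have $d_j=t$ and $|u_j|\gtrsim1$. By the residue theorem, the mean of $|f^{[j]}|$ over this circle is $\gtrsim|\beta|/t$. Integrate in polar coordinates, using the Cauchy--Schwarz inequality for the second estimate.
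\end{proof}

\subsection{A stopping time and a lower bound}

\begin{Lem}\label{L:stop}
Let $J\subset B$ have $m$ elements. For $j\in J$ let $y_j\ge0$ be constant on dyadic squares of side $r\delta_j$. Assume $\int_Sy_j\le\gamma|S|$ and $y_j\le m\gamma$. Then there are unions $V_j\subset S$ of squares of $\Q_j$ with
\[
|(K_j\cap S)\setminus V_j|\le|S|/16,\qquad\sum_{j\in J}\one_{V_j}y_j\le17m\gamma\quad\text{a.e.}
\]
\end{Lem}

\begin{proof}
The sum $\sum_{i\in J,\,i<j}y_i$ is constant on each square of $\Q_j$. Let $V_j$ consist of the squares on which it is at most $16m\gamma$. The first bound is Chebyshev's inequality. For the second, consider at each point the largest $j$ whose $V_j$ contains that point.
\end{proof}

\begin{Lem}\label{L:lower}
Let $J\subset B$ have $m\ge2^8$ elements. For $j\in J$ let $f_j\in\Hs^1(bD)$ and $U_j=\{|\beta_j(f_j)|\ge1/2\}$. If $\sum_J|U_j|\ge m|S|/4$, then
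\[
\int_S\Big(\sum_J|f_j^{[j]}|^2\Big)^{1/2}\gtrsim|S|\,(m\log m)^{1/2}.
\]
\end{Lem}

\begin{proof}
Note that $\sqrt m\le1/r$. By \eqref{E:logs}, Lemma \ref{L:stop} applies to $y_j=(e_j\wedge\sqrt m)^2$ with $\gamma=C\log m$. It gives sets $V_j$ with $\sum|U_j\cap V_j|\ge m|S|/8$. By the Cauchy--Schwarz inequality,
\[
(m\log m)^{1/2}\Big(\sum|f_j^{[j]}|^2\Big)^{1/2}\gtrsim\sum\one_{V_j}\,y_j^{1/2}\,|f_j^{[j]}| .
\]
In each square of $U_j\cap V_j$, take the annulus of Lemma \ref{L:res} with $t_1=m^{-1/2}$ and $t_2=1/8$. There $y_j^{1/2}\ge e_j/3$. So the right side has integral $\gtrsim m|S|\log m$ over $S$.
\end{proof}

\section*{Part II: Cauchy transforms}

\section{Two alternatives; proof of the main theorem}\label{S:alt}

\subsection{Splitting a test function}
Let $T$ be a Cauchy transform. Given $V_j$ and $t\in[r,1/8]$, choose a continuous function $0\le\theta_j\le1$ as follows. It equals $1$ within distance $t\delta_j/2$ of the poles in $V_j$, and it vanishes at distance $t\delta_j$ or more from them. Put
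\[
b_j=\theta_jF_j^{V_j},\qquad g_j=(1-\theta_j)F_j^{V_j}.
\]
By Lemma \ref{L:test},
\begin{equation}\label{E:split}
|b_j|\lesssim\one_{V_j}\one_{\{e_j\ge1/t\}}\,e_j,\qquad|g_j|\lesssim\tau+\one_{V_j}\,(e_j\wedge t^{-1}).
\end{equation}
Since $T$ reproduces $F_j^{V_j}W_j$, formula \eqref{E:resone} gives $\beta_j(T_jb_j)+\beta_j(T_jg_j)=1$ on $V_j$. Therefore
\begin{equation}\label{E:cover}
V_j\subset U_j^b\cup U_j^g,
\end{equation}
where $U_j^b=\{|\beta_j(T_jb_j)|\ge\frac12\}$ and $U_j^g=\{|\beta_j(T_jg_j)|\ge\frac12\}$. This is the only place where the reproducing property is used.

In the next two propositions $\kappa\ge2$ is a free parameter, $(\nu,S)$ is admissible, and $\nu$ is large in terms of $\kappa$. The constant $c>0$ and the implicit constants do not depend on $T$, $\kappa$, $\nu$ or $S$.

\subsection{Below $L^2$}

\begin{Prop}\label{P:below}
There are $f\in C(bD)$ and a function $G(z)\ge0$, supported in $S$ with $\|G\|_{L^2(\C)}\le|S|^{1/2}$, such that
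\[
\int_{S\times\Sp}|Tf|\ge c|S|
\]
and one of the following holds:
\begin{itemize}
\item[(i)] $|f|\le\kappa^{-1/2}(\tau+G)$;
\item[(ii)] $|f|\le\kappa^{1/2}G$, and $|\supp G|\lesssim r^{1/\kappa}|S|$.
\end{itemize}
\end{Prop}

\begin{proof}
Take $V_j=K_j\cap S$ and $t=r^{1/\kappa}$. By \eqref{E:cover}, one of the sums $\sum_B|U_j^g|$ and $\sum_B|U_j^b|$ is at least $M|S|/4$.

Suppose it is the first. Since $\log M\approx N$, Lemma \ref{L:lower} gives
\[
\int_S\Big(\sum_B|(T_jg_j)^{[j]}|^2\Big)^{1/2}\gtrsim|S|(MN)^{1/2}.
\]
By \eqref{E:split} and \eqref{E:logs}, we have $(\sum_B|g_j|^2)^{1/2}\lesssim M^{1/2}\tau+G_1$, where $G_1$ is supported in $S$ and $\|G_1\|_2^2\lesssim|S|MN/\kappa$. Apply Lemma \ref{L:transfer} and divide the resulting function by $C(MN)^{1/2}$. As $N\ge\kappa$, we obtain (i).

Suppose it is the second. Let $m=\lceil1/t\rceil$, so that $m\le M$ and $\log m\approx N/\kappa$. Let $J$ consist of the $m$ generations for which $|U_j^b|$ is largest. Then $\sum_J|U_j^b|\ge m|S|/4$, and Lemma \ref{L:lower} gives
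\[
\int_S\Big(\sum_J|(T_jb_j)^{[j]}|^2\Big)^{1/2}\gtrsim|S|(mN/\kappa)^{1/2}.
\]
By \eqref{E:logs}, the function $\sum_J|b_j|^2$ has integral $\lesssim|S|mN$. Its support has area $\lesssim mt^2|S|\lesssim t|S|$. Apply Lemma \ref{L:transfer} and divide by $C(mN/\kappa)^{1/2}$. We obtain (ii).
\end{proof}

\subsection{Above $L^2$}

\begin{Prop}\label{P:above}
There is $f\in C(bD)$ with $|f|\le\tau$ for which one of the following holds:
\begin{itemize}
\item[(i)] $\displaystyle\int_{S\times\Sp}|Tf|^2\ge c\kappa|S|$;
\item[(ii)] $\displaystyle\int_{E\times\Sp}|Tf|^2\ge c|S|/\kappa$ for some $E\subset S$ with $|E|\lesssim r^{1/\kappa}|S|$.
\end{itemize}
\end{Prop}

\begin{proof}
This time take $t=r^{1-1/\kappa}$. Let $m$ be the power of $2$ with $t^{-2}\le m<2t^{-2}$. For large $\nu$ it divides $M$, and we partition $B$ into groups of $m$ generations.

We use Lemma \ref{L:stop} twice, checking its hypotheses by \eqref{E:logs}. First we apply it on all of $B$, with $y_j=e_j^2\one_{\{e_j\ge1/t\}}$ and $\gamma=CN/\kappa$. This is allowed because $y_j\le r^{-2}=2^{\nu+9}M\le M\gamma$ for large $\nu$. Then we apply it on each group, with $y_j=(e_j\wedge t^{-1})^2\le m$ and $\gamma=CN$.

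Let $V_j$ be the intersection of the two sets obtained for generation $j$. Then $|V_j|\ge3|S|/8$. By \eqref{E:split},
\begin{equation}\label{E:inputs}
\sum_B|b_j|^2\lesssim\frac{MN}\kappa\,\tau^2,\qquad\sum_J|g_j|^2\lesssim mN\tau^2\quad\text{for each group }J .
\end{equation}
By \eqref{E:cover}, one of the sums $\sum_B|U_j^b|$ and $\sum_B|U_j^g|$ is at least $M|S|/8$.

Suppose it is the first. Lemma \ref{L:res}, with $t_1=r$ and $t_2=1/8$, gives
\[
\int_S\sum_B|(T_jb_j)^{[j]}|^2\gtrsim MN|S| .
\]
By Lemma \ref{L:transfer} and \eqref{E:inputs}, we obtain (i).

Suppose it is the second. Then some group $J$ has $\sum_J|U_j^g|\ge m|S|/8$. Put $t'=r^{1-1/(2\kappa)}$. Let $E$ be the union of the discs $|z-a_Q|<t'\delta_j$, over $j\in J$ and $Q\in\Q_j$ with $Q\subset S$. Then $|E|\lesssim mt'^2|S|\lesssim r^{1/\kappa}|S|$. Lemma \ref{L:res}, with $t_1=r$ and $t_2=t'$, gives
\[
\int_E\sum_J|(T_jg_j)^{[j]}|^2\gtrsim m|S|N/\kappa .
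\]
By Lemma \ref{L:transfer} and \eqref{E:inputs}, we obtain (ii).
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}
Take the first domain of Section \ref{S:constr}, and $S=[0,1]^2$.

If $T$ is not of type $(2,1)$, then (a) is clear. If it is, fix $\kappa$ so large that alternative (i) of Proposition \ref{P:below} is impossible. Then (ii) holds for all large $\nu$. Since $r_\nu\to0$, this gives (a) after multiplication by a constant.

Suppose the functions in (b) were uniformly integrable. They would then be bounded in $L^1$, which excludes alternative (i) of Proposition \ref{P:above} for a large fixed $\kappa$. Uniform integrability excludes (ii) for large $\nu$. This contradiction proves (b).

The sequence in (a) tends to $0$ in $L^p$ for every $p<2$, so no $T$ is of type $(p,1)$ with $p<2$. By (b), no $T$ is of type $(\infty,q)$ with $q>2$. Conversely, $\Sz$ is of type $(p,q)$ whenever $q\le2\le p$. \qed

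\medskip
\noindent\textbf{Remark A.} Suppose $T$ is of type $(\infty,1)$, as is the case for every weighted Cauchy--Szeg\H o projection. Then there is a single continuous $f$ with $Tf\notin L^q$ for all $q>2$. Otherwise Baire's theorem, applied to the closed sets $\{f:\|Tf\|_{2+1/l}\le l\}$, would make $T$ of type $(\infty,q)$ for some $q>2$.

\section{Divergence of the Cauchy--Szeg\H o integral}\label{S:div}

We now prove Theorem \ref{T:div}. Let $D$ be the first domain of Section \ref{S:constr}.

\subsection{The weakly pseudoconvex set}
Let $K$ be what remains of $[0,1]^2$ when the interiors of all the discs are removed. The weakly pseudoconvex set is $K\times\Sp$, and $|K|\ge3/4$.

The set $K\setminus K_j$ lies in collars of width $\sqrt2\,\delta_j$ around the discs of the generations $i<j$. Hence
\[
|K\setminus K_j|\lesssim\sum_{i<j}r(i)^2\,\frac{\delta_j}{r(i)\delta_i}\longrightarrow0
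\]
by dominated convergence. Consequently, if $S\subset[0,1]^2$ is a dyadic square with $|K\cap S|\ge3|S|/4$, then $(\nu,S)$ is admissible for all large $\nu$.

\subsection{The maximal function}
Let $X$ be the Fr\'echet space of all $f\in\bigcap_{p<2}L^p(bD)$ that vanish outside $[0,1]^2\times\Sp$. We first check that $\mathbf Sf$ is defined for $f\in X$.

Functions of different degrees of homogeneity in $w$ are orthogonal. So, for $t<1$ close to $1$, the Cauchy--Szeg\H o kernel satisfies
\[
\mathsf S\big((z_0,w_0),(z,w)\big)=\mathsf S\big((z_0,w_0/t),(z,tw)\big).
\]
As $(z,w)$ ranges over $[0,1]^2\times\Sp$, the point $(z,tw)$ stays in a compact subset of $D$. Thus the kernel is bounded there, locally uniformly in $(z_0,w_0)\in D$. It follows that $\mathbf S$ maps $X$ continuously into the holomorphic functions on $D$.

For $(z,w)\in[0,1]^2\times\Sp$ put
\[
\mathcal Nf(z,w)=\sup_{0<t<1}|\mathbf Sf(z,tw)| .
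\]
These segments are transversal to $bD$. If $f\in L^2$, Fatou's theorem on the slice discs gives $|\Sz f|\le\mathcal Nf$ almost everywhere.

The following reduction is due to Saks \cite{Sa}. Choose a sequence $f_i\in X$ for which $Z=\bigcap_i\{\mathcal Nf_i<\infty\}$ has the least possible measure. Then $\mathcal Nf<\infty$ almost everywhere on $Z$, for every $f\in X$.

On the other hand, some $f\in X$ has $\mathcal Nf=\infty$ almost everywhere off $Z$. To see this, let $f=\sum c_if_i$, where the $c_i$ are independent and uniformly distributed on intervals so short that the series converges absolutely in $X$. Consider a point where $\mathcal Nf_i=\infty$. Once the other coefficients are fixed, at most one value of $c_i$ makes $\mathcal Nf$ finite at that point. By Fubini's theorem, almost every choice of coefficients works.

It therefore suffices to show that $Z\cap(K\times\Sp)$ has measure zero.

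\subsection{Completion of the proof}
The set $Z$ is unique up to null sets, and $\mathbf S$ commutes with the unitary maps of $w$. Hence $Z=Z_0\times\Sp$ up to a null set. Suppose $|Z_0\cap K|>0$. For any $\epsilon\le1/4$ there is then a dyadic square $S$ with $|S\setminus(Z_0\cap K)|\le\epsilon|S|$.

Apply Proposition \ref{P:below} to $T=\Sz$ and this square. Since $\Sz$ is bounded on $L^2$,
\[
\int_{S\times\Sp}|\Sz f|\lesssim|S|^{1/2}\|f\|_2 .
\]
So alternative (i) is impossible for some fixed $\kappa$, which does not depend on $S$ or $\epsilon$. For large $\nu$ we obtain functions $f_\nu$ as in (ii). They satisfy $\|f_\nu\|_2\lesssim(\kappa|S|)^{1/2}$, and they tend to $0$ in $X$.

The integral of $|\Sz f_\nu|$ over $(S\setminus Z_0)\times\Sp$ is $\lesssim(\epsilon\kappa)^{1/2}|S|$. If $\epsilon$ was chosen small enough, we conclude that
\begin{equation}\label{E:onZ}
\int_Z|\Sz f_\nu|\ge c|S|/2 .
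\end{equation}

We now use Banach's principle \cite{Ba}. It states that if a sequence of continuous linear maps, from a Fr\'echet space into the measurable functions on a finite measure space, has an almost everywhere finite maximal function for each $f$, then this maximal function tends to $0$ in measure as $f\to0$. Thus $\mathcal Nf_\nu$, and with it $\Sz f_\nu$, tends to $0$ in measure on $Z$. As $\Sz f_\nu$ is bounded in $L^2$, it tends to $0$ in $L^1(Z)$. This contradicts \eqref{E:onZ}. \qed

\section{The limits of smoothness}\label{S:min}

\subsection{Proof of Theorem \ref{T:local} for $p>2$}
The geometric assertions were proved in Section \ref{S:constr}. Take $S=S_\nu$. These squares lie in a fixed compact subset of $\Omega$.

Suppose $T$ is of type $(p,p)$ with $p>2$, and let $|f|\le\tau$. For every measurable $E\subset S$, H\"older's inequality gives
\[
\int_{E\times\Sp}|Tf|^2\lesssim|E|^{1-2/p}\|f\|_p^2\lesssim(|E|/|S|)^{1-2/p}|S| .
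\]
This excludes alternative (i) of Proposition \ref{P:above} for a large fixed $\kappa$. It then excludes (ii) for large $\nu$, which is a contradiction.

\subsection{Proof of Theorem \ref{T:local} for $p<2$}
Both remaining assertions are contained in the next proposition. The splitting in its proof is in the spirit of \cite{Ro2}.

\begin{Prop}\label{P:factor}
Let $1\le p<2$, and let $D$ be any of the three domains. There is no pair of bounded operators
\[
\mathcal I:\Hs^p(bD)\to L^p(\mu),\qquad\mathcal P:L^p(\mu)\to L^p(bD),
\]
such that $\mathcal P$ has range in $\Hs^1(bD)$ and $\mathcal P\mathcal IF=F$ for all entire $F$.
\end{Prop}

\begin{proof}
Suppose such a pair exists. Constants may now depend on $p$ and on the two operators. Take $S=S_\nu$, and for $j\in B$ put $F_j=F_j^{K_j}$ and $f_j=\mathcal I(F_jW_j)$.

If $J\subset B$ has $m$ elements, we claim that
\begin{equation}\label{E:sub}
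\Big\|\Big(\sum_J|f_j|^2\Big)^{1/2}\Big\|_p\lesssim\Big\|\Big(\sum_J|F_j|^2\Big)^{1/2}\Big\|_{L^p(\Omega)}\lesssim|S|^{1/p}\big(m\log(2m)\big)^{1/2}.
\end{equation}
The first inequality follows from Khintchine's inequality. For the second, use Lemma \ref{L:test} and cut $e_j$ at height $\sqrt m$. The lower parts are estimated by \eqref{E:logs} and H\"older's inequality. By \eqref{E:weak}, the upper parts contribute to the $p$-th power at most
\[
\sum_J\int_{S\cap\{e_j>\sqrt m\}}e_j^p\lesssim m^{p/2}|S| .
\]

At each point arrange the numbers $|f_j|$, $j\in B$, in decreasing order as $f_1^*\ge\dots\ge f_M^*$, breaking ties by index. A random subset $J$ of size $\lceil M/l\rceil$ contains one of the first $l$ indices with probability at least $1-1/e$. Averaging the $p$-th power of \eqref{E:sub} over such subsets gives
\begin{equation}\label{E:rank}
\|f_l^*\|_p^p\lesssim|S|\Big(\frac Ml\log\frac{2M}l\Big)^{p/2}.
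\end{equation}

Let $\epsilon$ be a small power of $2$, and take $\nu$ large. Let $b_j$ equal $f_j$ at the points where $j$ is among the first $\epsilon M$ indices, and $0$ elsewhere. Put $g_j=f_j-b_j$. By \eqref{E:rank},
\begin{equation}\label{E:bg}
\sum_B\|b_j\|_p^p\lesssim\epsilon'M|S|,\qquad\Big\|\Big(\sum_B|g_j|^2\Big)^{1/2}\Big\|_p\le C_\epsilon M^{1/2}|S|^{1/p}.
\end{equation}
Here $\epsilon'=\int_0^\epsilon(x^{-1}\log(2/x))^{p/2}\,dx$, which tends to $0$ with $\epsilon$ because $p<2$.

Lemma \ref{L:res}, with $t_1=1/16$ and $t_2=1/8$, together with \eqref{E:paley} gives
\[
\int_{K_j}|\beta_j(\mathcal Pb_j)|\lesssim\int_{S\times\Sp}|\mathcal Pb_j|\lesssim|S|^{1-1/p}\|b_j\|_p .
\]
By \eqref{E:bg} and H\"older's inequality, the sum of these terms over $B$ is $\lesssim(\epsilon')^{1/p}M|S|$. So we can fix $\epsilon$, independently of $\nu$, such that
\[
\sum_B\big|\{|\beta_j(\mathcal Pb_j)|\ge\tfrac12\}\big|\le M|S|/4 .
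\]
Now $\beta_j(\mathcal Pf_j)=1$ on $K_j$, by \eqref{E:resone}. Hence Lemma \ref{L:lower} applies to the functions $\mathcal Pg_j$, and
\[
\int_S\Big(\sum_B|(\mathcal Pg_j)^{[j]}|^2\Big)^{1/2}\gtrsim|S|(M\log M)^{1/2}.
\]

Let $\varepsilon_i$ be independent random signs, and put $g=\sum_B\varepsilon_ig_i$. Then $(\mathcal Pg_j)^{[j]}=\mathbb E\,[\varepsilon_j(\mathcal Pg)^{[j]}]$. By Minkowski's inequality, \eqref{E:paley} and \eqref{E:bg}, the same integral is
\[
\lesssim\mathbb E\int_{S\times\Sp}|\mathcal Pg|\lesssim|S|^{1-1/p}\,\mathbb E\|g\|_p\lesssim C_\epsilon|S|M^{1/2}.
\]
This is absurd as $\nu\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{T:qa}}
The class $\mathcal E$ is closed under products, differentiation and composition. By Komatsu's theorem \cite{Kom}, the integral curves of a vector field of class $\mathcal E$ are of class $\mathcal E$.

Suppose first that $\mathcal E$ is not quasi-analytic. By the Denjoy--Carleman theorem \cite[\S1.3]{Ho}, there are nonnegative bump functions with
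\[
|\partial^\alpha\eta|\le C_h\,h^{|\alpha|}|\alpha|!\,m_{|\alpha|}\qquad\text{for every }h>0 .
\]
This property survives translation, dilation and averaging over rotations. Use such functions to build $\eta$ and $\chi_0''$. Their strict positivity was needed only to identify the weakly pseudoconvex set, so it plays no part in Theorem \ref{T:main}.

Each $k_j\psi_j$ then has finite norm $\sup_\alpha\sup_{\Delta_4}|\partial^\alpha(\cdot)|/(|\alpha|!\,m_{|\alpha|})$. Impose \eqref{E:kchoice} for this norm as well. It follows that $\psi\in\mathcal E$, and hence $\rho\in\mathcal E$.

Suppose now that $\mathcal E$ is quasi-analytic, and let $\rho\in\mathcal E$ define a bounded pseudoconvex domain in $\C^2$. By \cite{NRSW}, $\Sz$ is bounded on $L^p$, $1<p<\infty$, provided the domain has finite type. We check this by adapting the real-analytic case \cite{DF}.

Write $L=\rho_w\partial_z-\rho_z\partial_w=X_1+iX_2$ with $X_1,X_2$ real, and let $\lambda$ be the Levi form evaluated on $L$. The compact set $Y$ of points of infinite type is the common zero set in $bD$ of $\lambda$ and all its iterated derivatives along $X_1$ and $X_2$ \cite{Ko}. On an integral curve of $X_1$ or $X_2$ that starts in $Y$, each of these functions is of class $\mathcal E$ and flat at the initial point. It therefore vanishes identically. So both flows preserve $Y$.

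If $Y$ is not empty, let $v=|z|^2+|w|^2$ attain its maximum over $Y$ at $x$. Then $Lv=0$ and $(X_1^2+X_2^2)v\le0$ at $x$. On the other hand,
\[
L\overline Lv=|L|^2+L'v,
\]
where $L'$ is the $(0,1)$ part of $[L,\overline L]$. Applying $L$ to the identity $\overline L\rho=0$ gives $L'\rho=-\lambda$, which vanishes at $x$. So $L'$ is a multiple of $\overline L$ at $x$, and $L'v(x)=0$. Hence $(X_1^2+X_2^2)v=\Re L\overline Lv=|L|^2>0$ at $x$. This contradiction shows that $Y$ is empty. \qed

\end{document}
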